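\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textit{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ee}{\mathbf{e}_1}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Thrust and drag in the steady Navier--Stokes problem in a half plane at large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A localized force moves through a plane viscous fluid along a shear-free wall or, equivalently, along an axis of symmetry. Its curl has one sign on each side of the axis, and no smallness is assumed. For a thrust, we prove that a steady flow with the prescribed velocity at infinity exists at every Reynolds number. For a drag exceeding the Rankine--Froude limit, we prove that steady flows with a wake of bounded width do not exist at large Reynolds number. The second result rests on a rigidity theorem for Euler flows which allows arbitrary patterns of closed streamlines.
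\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the stationary flow created by a localized force that travels at unit speed parallel to a wall on which the fluid slips freely. Let $\Omega_+=\{\xx=(x,y)\in\R^2\mid y>0\}$. In the frame of the force, the velocity $\uu=(u_1,u_2)$ and the pressure $p$ satisfy
\begin{equation}\label{NS}
-\nu\Delta\uu+(\uu\cdot\nabla)\uu+\nabla p=\ff,\qquad \nabla\cdot\uu=0
\end{equation}
in $\Omega_+$, together with
\begin{equation}\label{BC}
u_2=\partial_yu_1=0\ \text{ on }\partial\Omega_+,\qquad \lim_{|\xx|\to\infty}\uu(\xx)=\ee=(1,0).
\end{equation}
We call this Problem 1. We take $\ff\in\mathcal C_c^\infty(\R^2)$ with $f_1$ even and $f_2$ odd in $y$. A \emph{solution} is smooth and has a finite Dirichlet integral. By reflection, solutions of Problem 1 are the mirror-symmetric solutions of \eqref{NS} in the whole plane that tend to $\ee$. We set
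\[
\mu=\partial_yf_1-\partial_xf_2,\qquad m=\int_{\Omega_+}\mu\,d\xx=-\int_\R f_1(x,0)\,dx .
\]
The force is \emph{resistive} if $\mu\ge0$ in $\Omega_+$, and \emph{propulsive} if $\mu\le0$ in $\Omega_+$. The standard examples are $\ff=\mp k\,\ee$ with $k\geq 0$ nonincreasing in $|y|$. These are the actuator models of a turbine or screen, and of a propeller.

\medskip

When the fluid adheres to the wall, Hardy's inequality ties weak solutions to the prescribed velocity at infinity. In that setting M.~Hillairet and P.~Wittwer \cite{HW} proved uniqueness and sharp decay for the flow around a small body. On a shear-free wall this inequality is lost, and one meets the difficulty left open by J.~Leray \cite{Leray}: a limit of solutions in invading domains is not known to have the right velocity at infinity.

For flow past an obstacle, existence is known at small Reynolds number, by R.~Finn and D.R.~Smith \cite{FS} and, for Leray's solutions, by M.~Korobkov and X.~Ren \cite{KR}. G.~Zhang \cite{Zhang} recently replaced smallness by an explicit bound on the Dirichlet integral. For a compactly supported force in the plane, J.~Guillod, M.~Korobkov and X.~Ren \cite{GKR} obtain a prescribed nonzero limit when it is large compared with the force; see also \cite{Galdi,Watanabe}. They single out the case of arbitrary data as the key open problem.

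A second question is what steady flows look like when $\nu\to0$. For a bluff body, A.~Acrivos and coauthors \cite{Acrivos} proposed an eddy of length $O(1/\nu)$ and bounded width. The computations of B.~Fornberg \cite{Fornberg} and the formal theories of F.T.~Smith \cite{Smith} and S.I.~Chernyshenko \cite{Cher} indicate instead that the width grows without bound. For a resistive force, the momentum theory of Rankine and Froude \cite{Glauert} gives the speed $\sqrt{1-2m}$ at the center of the wake, and has no solution for $m>1/2$. It does not exclude a long eddy in which viscosity restores the missing head. To our knowledge, unbounded widening of a steady wake has not been proved, either for a body or for a force.

\medskip

We address both questions for Problem 1. We measure the width of the wake by the maximal displacement thickness
\[
W(\uu)=\sup_{(x,y)\in\Omega_+}\left|\int_0^y\bigl(1-u_1(x,t)\bigr)\,dt\right| .
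\]
This is the largest distance by which a streamline is displaced from its height in the uniform flow. Our main results are the following.

\begin{theorem}\label{drag}
Let $\ff$ be resistive with $m>1/2$. For every $M<\infty$ there is $\nu_0>0$ such that, for $0<\nu<\nu_0$, Problem 1 has no solution with $W(\uu)\le M$.
\end{theorem}

\begin{theorem}\label{thrust}
Let $\ff$ be propulsive. Then Problem 1 has a solution for every $\nu>0$.
\end{theorem}

Theorem \ref{drag} covers the whole range in which momentum theory fails. It applies to all solutions, with no assumption on the length or number of eddies, on the size of the velocity, or on the validity of a boundary layer expansion. Theorem \ref{thrust} solves the problem of \cite{GKR} for symmetric propulsive forces of any size.

We do not settle Leray's problem. Theorem \ref{drag} leaves two possibilities as $\nu\to0$: solutions cease to exist, or their width tends to infinity. We expect the first, but do not prove it. Our arguments also use the sign of the vorticity, which a no-slip obstacle does not provide.

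\medskip

The proof of Theorem \ref{drag} has three steps. In Section \ref{sec_euler} we show that an Euler flow of bounded width, with bounded nonnegative vorticity that vanishes upstream, must return arbitrarily close to the uniform flow downstream. In Section \ref{sec_drag} we show that viscous solutions of bounded width would contain reverse flow at a distance of order $1/\nu$ \emph{upstream} of the force. We then pass to the limit at the upstream end of the retarded region, and obtain an Euler flow of the excluded type. Theorem \ref{thrust} is proved in Section \ref{sec_thrust}.

\subsection{Notation}

The stream function $\psi$ is defined by $\uu=(\psi_y,-\psi_x)$ and $\psi(x,0)=0$. We set
\[
\omega=\Delta\psi,\qquad \phi=y-\psi .
\]
Thus $W(\uu)=\sup|\phi|$ and $|\nabla\phi|=|\uu-\ee|$. Solutions of Problem 1 satisfy
\begin{equation}\label{vort}
\uu\cdot\nabla\omega-\nu\Delta\omega=\mu\ \text{ in }\Omega_+,\qquad \omega=0\ \text{ on }\partial\Omega_+ .
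\end{equation}
Integrals with no indicated domain or variable are over $\Omega_+$, and $B_r$ is the disc of radius $r$ about the origin. We fix a smooth even function $\zeta_0$, equal to $1$ on $[0,1]$, nonincreasing on $[1,2]$ and zero on $[2,\infty)$.

\begin{lemma}\label{high}
Given $M$ and $\Lambda$, there is $Y_0$ with the following property. If $|\phi|\le M$ and $0\le-\Delta\phi\le\Lambda$ in a disc of radius $Y_0$, then $|\nabla\phi|\le1/4$ at its center.
\end{lemma}

\begin{proof}
Otherwise, compactness in $\mathcal C^1_{loc}$ yields a nonconstant bounded superharmonic function on $\R^2$, which is impossible.
\end{proof}

\section{Euler flows which are irrotational upstream}\label{sec_euler}

This section is devoted to the following theorem.

\begin{theorem}\label{euler}
Let $\psi\in\mathcal C(\overline{\Omega_+})$ vanish on $\partial\Omega_+$ and satisfy, in the sense of distributions,
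\[
|\phi|\le M,\qquad 0\le\omega\le\Lambda,\qquad \nabla\cdot(\omega\uu)=0,\qquad \omega=0\ \text{ for }x<0 .
\]
Then there is a sequence $X_j\to+\infty$ such that $\sup_{y\ge0}|\uu(X_j,y)-\ee|\to0$.
\end{theorem}

The vorticity need not be continuous, nor a function of $\psi$. We compare the flow force, in the sense of Benjamin and Lighthill \cite{BL}, with that of the upper envelope of $\psi$ far downstream. The comparison is a variant of continuous Steiner symmetrization \cite{Brock}. It uses the monotonicity of the interaction between two intervals, as in \cite{CHVY,GPSY}.

\subsection{Bernoulli function and flow force}

By odd reflection and elliptic estimates, $\psi\in W^{2,p}_{loc}$ for all $p<\infty$, and $\nabla\psi$ is bounded and uniformly continuous. The maximum principle gives $\phi\ge0$. Since $\nabla\cdot(\omega\uu)=0$, there is a Lipschitz function $\Phi$ with
\begin{equation}\label{bern}
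\nabla\Phi=\omega\nabla\psi ,
\end{equation}
and we choose $\Phi=0$ for $x<0$. Taking $\psi$ as a local coordinate shows that $\Phi$ is constant on each level arc on which $\nabla\psi\ne0$. Moreover $|\dot\Phi|\le\Lambda|\dot\psi|$ along almost every segment, and hence along every segment by continuity. In particular $\Phi=0$ on the wall.

By Lemma \ref{high}, the level sets $\{\psi=s\}$ with $s\ge Y_0$ are graphs over $\R$, so they enter $\{x<0\}$. With $Y_1=Y_0+M$, the gradient estimate for harmonic functions then gives
\begin{equation}\label{far}
\Phi=\omega=0\ \text{ for }y\ge Y_1,\qquad |\nabla\phi|\le\frac{C}{1+y}\ \text{ in }\Omega_+ .
\end{equation}
From \eqref{bern} we get $\partial_x[\Phi+\frac12(\phi_y^2-\phi_x^2)]=\partial_y(\phi_x\phi_y)$. As $x\to-\infty$, the translates of $\phi$ tend to zero in $\mathcal C^1_{loc}$, because any limit is bounded, harmonic and zero on the wall. Hence the flow force vanishes:
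\begin{equation}\label{force}
\int_0^\infty\Bigl[\Phi+\tfrac12(\phi_y^2-\phi_x^2)\Bigr](x,y)\,dy=0\qquad\forall\,x\in\R .
\end{equation}

\begin{lemma}\label{tree}
For every polygonal path $\Gamma\subset\overline{\Omega_+}$ from $a$ to $b$,
\begin{equation}\label{T}
|\Phi(a)-\Phi(b)|\le\Lambda\Bigl(2\max_\Gamma\psi-\psi(a)-\psi(b)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\{\psi>s\}$ is connected for $s\ne0$. One component contains all points with $y$ large. If $s<0$, it also contains a vertical half-line far upstream, and therefore a strip along the wall. Any other component $U$ would have bounded height and satisfy $\psi=s$ on $\partial U$. Then $(\psi-s)\mathbf 1_U$ would be bounded, subharmonic and nonconstant on $\R^2$, which is impossible.

By the Morse--Sard theorem for $W^{2,p}_{loc}(\R^2)$, $p>2$ \cite{dP}, almost every $s$ is a regular value of $\psi$. Let $s\ne0$ be one, and let $a',b'\in\{\psi=s\}$ be joined by an open path in $\{\psi<s\}$. The level curve through $a'$ is a closed curve or a properly embedded line, so it separates the plane. The path lies on one side and $\{\psi>s\}$ on the other. As $b'$ is in the closure of both, it lies on this curve. Thus $\Phi(a')=\Phi(b')$.

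Now parametrize $\Gamma$ by $t$. A change of variables gives
\[
\Phi(b)-\Phi(a)=\int_\R\ \sum_{t:\,\psi=s}\operatorname{sgn}(\dot\psi)\,\frac{\dot\Phi}{\dot\psi}\;ds .
\]
For almost every $s$ the sum is finite, and its points are $\mathcal C^1$ functions of the level near $s$. Consider a component of $\{t\mid\psi<s\}$ containing neither end of $\Gamma$. We have shown that $\Phi$ agrees at its two endpoints, so the derivatives $\dot\Phi/\dot\psi$ with respect to $s$ agree too, and the two terms cancel. There remains at most one term for $\psi(a)<s<\max_\Gamma\psi$ and one for $\psi(b)<s<\max_\Gamma\psi$. Each is bounded by $\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{euler}}

Consider all limits in $\mathcal C^1_{loc}\times\mathcal C_{loc}$ of translates $(\psi,\Phi)(\cdot+X_j,\cdot)$ with $X_j\to+\infty$. They form a compact set that is invariant under horizontal translations. Let $\mathcal K$ be a minimal nonempty compact invariant subset. By \eqref{far}, it suffices to show that $\mathcal K$ contains the uniform flow.

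From now on $(\psi,\Phi)$ denotes an element of $\mathcal K$. It satisfies \eqref{bern}--\eqref{T}, and $\Phi=0$ on the wall. All orbits are dense in $\mathcal K$, so the envelope
\[
\psi^*(y)=\sup_{x\in\R}\psi(x,y)
\]
is the same for all elements. It is a supremum of subharmonic functions, hence convex. We have $\psi^*(0)=0$, and $q=(\psi^*)'$ satisfies $|1-q|\le C/(1+y)$.

Apply \eqref{T} on horizontal segments. We find that $\Phi(x,y)$ has a limit $\Phi^*(y)$ as $\psi(x,y)\to\psi^*(y)$, and that
\begin{equation}\label{close}
|\Phi-\Phi^*|\le\Lambda(\psi^*-\psi).
\end{equation}
By density of orbits, $\Phi^*$ is also common to all elements. Next apply \eqref{T} on segments joining almost maximal points at heights $y_1$ and $y_2$. By convexity of $\psi^*$,
\[
|\Phi^*(y_1)-\Phi^*(y_2)|\le\Lambda|\psi^*(y_1)-\psi^*(y_2)| .
\]
Hence $\Phi^*=H(\psi^*)$, where $H$ is Lipschitz on $[\min\psi^*,\infty)$, $H(0)=0$, and $H(s)=0$ for large $s$. The next two lemmas are proved below.

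\begin{lemma}\label{env}
The function $H$ is nondecreasing, and $H\ge-1/2$.
\end{lemma}

\begin{lemma}\label{steiner}
We have $\displaystyle\int_0^\infty\Bigl[\tfrac12(1-q)^2+H(\psi^*)\Bigr]dy\le0$.
\end{lemma}

By Lemma \ref{env}, $V=\sqrt{1+2H}$ is well defined, and $V=1$ on $[0,\infty)$. We write
\[
\tfrac12(1-q)^2+H(\psi^*)=\tfrac12\bigl(q-V(\psi^*)\bigr)^2+q\,\bigl(V(\psi^*)-1\bigr).
\]
The integral of the last term is $\int_0^\infty(V(s)-1)\,ds=0$. Lemma \ref{steiner} therefore gives $q=V(\psi^*)\ge0$. Consequently $\psi^*\ge0$, so that $q=1$ and $\psi^*=y$. Some element of $\mathcal K$ then has $\phi(0,1)=0$. Since $\phi$ is nonnegative and superharmonic, this element is the uniform flow. This proves Theorem \ref{euler}.

\subsection{Proof of Lemma \ref{env}}

Let $y_*$ be the largest minimizer of $\psi^*$, and let $y_0>y_*$. Choose $q_0\in(0,1/2]$ and then $\tau>0$ such that $q\ge2q_0$ on $(y_0-2\tau,\infty)\subset(y_*,\infty)$, and such that $\psi_y$ varies by at most $q_0/2$ on segments of length $\tau$. Set $\sigma=q_0\tau$ and
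\[
N=\{(x,y)\mid |y-y_0|<\sigma,\ \psi(x,y)>\psi^*(y)-\sigma\}.
\]
For $(x,y)\in N$ we have
\[
\psi(x,y)\ge\psi^*(y-\tau)+q_0\tau\ge\psi(x,y-\tau)+q_0\tau .
\]
Hence $\psi_y\ge q_0/2$ on $\{x\}\times[y-\tau,y]$, and $s=\psi(x,y)$ equals $\psi^*(y')$ for some $y'\in[y-\tau,y]$. The path going down from $(x,y)$ to $(x,y')$, and then horizontally to an almost maximal point, stays in $\{\psi\le s\}$. By \eqref{T}, $\Phi(x,y)=\Phi^*(y')=H(s)$. It follows from \eqref{bern} that $\omega=H'(\psi)$ almost everywhere in $N$.

Let $(x_j)$ be dense in $\R$, and let $\Psi_k=\max_{j\le k}\psi(\cdot+x_j,\cdot)$. Then $\Psi_k\to\psi^*$ uniformly on the box $(0,1)\times(y_0-\sigma,y_0+\sigma)$. For large $k$, Kato's inequality gives on this box
\[
\Delta\Psi_k\ge H'(\Psi_k)\ge0,\qquad\text{and also}\qquad \partial_y\Psi_k\ge q_0/2 .
\]
The last bound allows us to approximate $H'$ in $L^1$ by continuous functions, uniformly in $k$. So $H'(\Psi_k)\to H'(\psi^*)$ in $L^1$ of the box. We conclude that
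\[
0\le H'(\psi^*)\,dy\le dq\qquad\text{on }(y_*,\infty).
\]
Thus $H$ is nondecreasing. Moreover $\frac12q^2-H(\psi^*)$ is nondecreasing on $(y_*,\infty)$ and tends to $1/2$, which gives $H\ge-1/2$.

\subsection{Proof of Lemma \ref{steiner}}

Choose a translation invariant probability measure on $\mathcal K$. For a field $w$ attached to the elements of $\mathcal K$, let $\av{w}(y)$ be the expectation of $\int_0^1w(x,y)\,dx$. By invariance, we may equally average over any other interval. Set
\[
h=\psi^*-\psi,\qquad\text{so that}\qquad 0\le h\le M,\quad |\nabla h|\le\frac C{1+y},\quad h(x,0)=0 .
\]
By minimality, for fixed $y$ and $\eta>0$ the components of $\{x\mid h(x,y)>\eta\}$ have uniformly bounded length.

If $h_x(x,y)\neq0$, then $x$ is an endpoint of exactly one component $I$ of $\{h(\cdot,y)>h(x,y)\}$. Let $c=c(x,y)$ be the midpoint of $I$, and put
\[
\dot h=-(x-c)\,h_x=\tfrac12|I|\,|h_x|\ge0 ,
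\]
with $\dot h=0$ where $h_x=0$. This is the variation of $h$ when each such interval is dilated about its own midpoint.

\medskip\noindent\emph{Step 1: three identities.}
Let $(a,b)$ be a component of $\{h(\cdot,y)>\eta\}$, and let $w$ be one of $-h$, $-h^2/2$ and $\Phi$. Then $|w_x|\le C|h_x|$, and $w$ takes the same value at both ends of every interval $I$; for $\Phi$ this is \eqref{T}. The two ends also have the same $c$, so the cancellation in the proof of Lemma \ref{tree} gives $\int_a^bc\,w_x\,dx=0$. Therefore
\[
\int_a^b(x-c)\,w_x\,dx=\int_a^b\bigl(w(a)-w\bigr)\,dx .
\]
We sum over the components contained in $(-X,X)$, divide by $2X$, and take expectations. Letting $X\to\infty$ and then $\eta\to0$, we obtain from \eqref{bern} and \eqref{close}, for almost every $y$,
\begin{equation}\label{three}
\av{\dot h}=\av h,\qquad 2\av{\dot h\,h}=\av{h^2},\qquad \av{\dot h\,\omega}=\Phi^*-\av\Phi .
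\end{equation}

\noindent\emph{Step 2: an inequality on the line.}
Let $G$ be the heat kernel on $\R$ at time $t$. For nonnegative Lipschitz functions $g,k$ of compact support, with $\dot g,\dot k$ defined as above, we claim that
\begin{equation}\label{line}
\int_\R\bigl(\dot g\;G*k+\dot k\;G*g\bigr)\,dx\ge\int_\R\bigl(g\;G*k+2t\,g'\;G*k'\bigr)\,dx .
\end{equation}
By the layer cake and coarea formulas, it suffices to treat indicator functions of intervals with midpoints $c_1,c_2$, for which $\dot g=-(x-c_1)g'$ and $\dot k=-(x-c_2)k'$. Since $G+xG'=-2tG''$, the terms $-xg'$ and $-xk'$ produce exactly the right-hand side. The remainder is $-(c_1-c_2)E'(c_1-c_2)$, where $E(c_1-c_2)=\int_\R g\;G*k\,dx$. The function $E$ is a convolution of symmetric decreasing functions, hence symmetric decreasing. So the remainder is nonnegative.

Apply \eqref{line} to $(h(\cdot,y)-\eta)_+$ and $(h(\cdot,y')-\eta)_+$, keeping only the components contained in $(-X,X)$. Averaging as in Step 1 shows that \eqref{line} holds for $h(\cdot,y)$ and $h(\cdot,y')$, with $\av\cdot$ in place of the integral.

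\medskip\noindent\emph{Step 3: conclusion.}
Let $Y\ge Y_1$ and $\theta=\zeta_0(y/Y)$. Set $g=\theta h$ and $\dot g=\theta\dot h$, and extend $g$, $\dot g$ and $\omega$ by zero to $y<0$. Let $P_t$ be the heat semigroup of the plane, and $Q_t=t^{-1}\int_0^tP_s\,ds$. We multiply the averaged inequality by $\theta(y)\theta(y')G(y-y')$ and integrate. With \eqref{three} this gives
\[
\int_\R\av{\dot g\;Q_t(-\Delta g)}\,dy=\frac1t\int_\R\av{\dot g\,(g-P_tg)}\,dy
\le\int_\R\Bigl\langle\tfrac12\nabla g\cdot Q_t\nabla g-g_x\,P_tg_x\Bigr\rangle\,dy .
\]
The right-hand side tends to $\frac12\int_\R\av{g_y^2-g_x^2}\,dy$ as $t\to0$. On the left, $\dot g\ge0$ and $-\Delta g\ge\omega-\lambda$, where
\[
\lambda=\theta\,dq+C\delta_0+CY^{-2}\mathbf 1_{[Y,2Y]}\,dy
\]
is a finite measure in the variable $y$ alone. The function $\av{\dot g}=\theta\av h$ is continuous and vanishes at $y=0$, and $Q_t\omega\to\omega$ boundedly almost everywhere. Letting $t\to0$ and then $Y\to\infty$, we get
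\[
\int_0^\infty\bigl(\Phi^*-\av\Phi\bigr)\,dy\le\frac12\int_0^\infty\av{h_y^2-h_x^2}\,dy+\int_0^\infty\av h\,dq .
\]
The last integral equals $\int_0^\infty(1-q)\av{h_y}\,dy$. Since $\phi_x=h_x$ and $\phi_y=1-q+h_y$, this inequality reads
\[
\int_0^\infty\Bigl[\tfrac12(1-q)^2+\Phi^*\Bigr]dy\le\int_0^\infty\Bigl\langle\Phi+\tfrac12(\phi_y^2-\phi_x^2)\Bigr\rangle\,dy .
\]
The right-hand side is zero by \eqref{force}.

\section{Resistive forces at small viscosity}\label{sec_drag}

We prove Theorem \ref{drag} by contradiction. Assume that there are solutions with $W(\uu)\le M$ for a sequence $\nu\to0$. We omit the index, and $C$ denotes constants depending only on $M$ and $\ff$. The main step is the following proposition.

\begin{proposition}\label{reverse}
There are $\eta>0$ and $\Lambda<\infty$ such that, with $d=\eta/\nu$ and for all small $\nu$:
\begin{enumerate}
\item[(i)] $u_1(x,0)<-1$ for some $x\in[-2d,-d]$;
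\item[(ii)] $0\le\omega\le\Lambda$ for $x\le-d/2$.
\end{enumerate}
\end{proposition}

The force creates vorticity at the rate $m$. We shall see that the wall absorbs almost none of it within the distance $d$, and that the flux downstream cannot exceed $1/2$. The rest must travel upstream.

\subsection{A priori estimates}

By interior regularity, $\omega\to0$ at infinity. The maximum principle gives $\omega\ge0$, and then $0\le\phi\le M$.

\begin{lemma}\label{apriori}
We have
\begin{equation}\label{global}
\int\mu\,\omega+\nu\int\bigl(\omega^2+|\nabla\omega|^2\bigr)\le C .
\end{equation}
For $1\le Y\le d$,
\begin{equation}\label{kin}
\int_{|x|<4d,\ y<4Y}y\,\omega\le Cd,\qquad \int_{|x|<4d,\ Y<y<4Y}|\uu-\ee|^2\le\frac{Cd}Y .
\end{equation}
For $\delta>0$ and $0\le\chi\in\mathcal C_c^\infty(\overline{\Omega_+})$,
\begin{equation}\label{band}
\int_{|\psi|<\delta}\chi\,|\uu|^2\le\delta\int\bigl(\chi\,\omega+|\psi|\,|\Delta\chi|\bigr).
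\end{equation}
\end{lemma}

\begin{proof}
First, $\int\mu\omega=-\int\phi\,\Delta\mu\le C$. We test \eqref{vort} with $\omega\,\zeta_0(|\xx|/R)$ and let $R\to\infty$. As $\omega\in L^2$ and $\uu\in L^\infty$, this gives $\nu\int|\nabla\omega|^2=\int\mu\omega$.

Next we test with $\phi\,\zeta_0(|\xx|/R)$. Here $\omega\,\uu\cdot\nabla\phi=-\phi_x\Delta\phi$ is a divergence of quadratic expressions in $\nabla\phi$. The cut-off errors tend to zero, because $\int_{B_{4R}}|\omega|=o(R)$ and
\[
\int_{B_{2R}}|\nabla\phi|^2\le C\Bigl(1+\int_{B_{4R}}|\omega|\Bigr).
\]
Hence $\nu\int\omega^2=\int\mu\phi\le C$.

The first bound in \eqref{kin} follows by testing $-\Delta\phi=\omega$ with $y\,\zeta_0(x/4d)\zeta_0(y/4Y)$. The second is Caccioppoli's inequality for the nonnegative subharmonic function $M-\phi$.

For \eqref{band}, let $b''=\mathbf 1_{(-\delta,\delta)}$ with $b(0)=b'(0)=0$, and test $\Delta b(\psi)=b''(\psi)|\uu|^2+b'(\psi)\omega$ with $\chi$.
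\end{proof}

Let now $0<\eta<1/4$, $d=\eta/\nu$, $\delta=\eta^{1/2}$ and $\zeta=\zeta_0(x/d)$. We use \eqref{kin} above the height $\eta^{1/3}$, and \eqref{global} below it. This gives $\int_{|x|<4d,\,y<4Y}\omega\le Cd\,\eta^{-1/3}$. Since $|\psi|<2\delta$ implies $y<M+1$, estimate \eqref{band} yields, for small $\nu$,
\begin{equation}\label{thin}
\int_{|x|<2d,\ |\psi|<2\delta}|\uu|^2\le Cd\,\eta^{1/6},\qquad \int_{|x|<2d,\ y<2Y}|\uu|^2\le C_{\eta,Y}\,d .
\end{equation}

\subsection{Proof of Proposition \ref{reverse}}

We begin with the vorticity absorbed by the wall,
\[
A=\nu\int_\R\zeta\,\omega_y(x,0)\,dx\ge0 .
\]

\begin{lemma}\label{wall}
We have $\lim_{\eta\to0}\limsup_{\nu\to0}A=0$.
\end{lemma}

\begin{proof}
Let $\kappa=\zeta_0(\psi/\delta)$, so that $\uu\cdot\nabla\kappa=0$. We first bound $\int\kappa\mu$. Let $\chi\in\mathcal C_c^\infty(\Omega_+)$ with $0\le\chi\le1$. Testing \eqref{vort} with $\chi^2\kappa^2/(1+\omega)$ gives Moser's logarithmic estimate
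\[
\int\frac{\chi^2\kappa^2\mu}{1+\omega}\le\int\kappa^2\log(1+\omega)\,|\uu|\,|\nabla\chi^2|+\nu\int|\nabla(\chi\kappa)|^2\le C_\chi\bigl(\delta^{1/2}+\nu/\delta\bigr).
\]
We used $\log^2(1+\omega)\le\omega$, the local $L^1$ bound on $\omega$ contained in \eqref{kin}, and \eqref{band}. By the Cauchy--Schwarz inequality and \eqref{global},
\begin{equation}\label{source}
\int\kappa\mu\le\int(1-\chi)\mu+C_\chi\bigl(\delta^{1/2}+\nu/\delta\bigr)^{1/2}.
\end{equation}

Let $K\ge1$, and let $\beta$ be smooth, concave and nondecreasing, with $\beta(s)=s$ for $s\le K$ and $\beta\le2K$. Then
\begin{equation}\label{beta}
(\uu\cdot\nabla-\nu\Delta)\beta(\omega)=\beta'(\omega)\mu+\nu|\beta''(\omega)|\,|\nabla\omega|^2 .
\end{equation}
The function $\omega-\beta(\omega)$ has compact support in $\Omega_+$. Integrating its equation, we find
\[
\nu\int|\beta''(\omega)|\,|\nabla\omega|^2=\int(1-\beta'(\omega))\mu\le C/K .
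\]
Testing \eqref{beta} with $\zeta\kappa$ now gives
\[
A\le\int\kappa\mu+\frac CK+2K\int\kappa\,|\uu|\,|\zeta'|+\nu\int|\nabla\omega|\,|\nabla(\zeta\kappa)| .
\]
By \eqref{thin}, the third term is at most $CK\eta^{1/12}$. By \eqref{global} and \eqref{thin}, the fourth is at most
\[
C\nu^{1/2}\bigl(d^{-1/2}+\delta^{-1}d^{1/2}\eta^{1/12}\bigr)=C\nu\,\eta^{-1/2}+C\eta^{1/12}.
\]
We insert \eqref{source} and let, in this order, $\nu\to0$, $\eta\to0$, $K\to\infty$ and $\chi\to1$.
\end{proof}

Let $\varepsilon=(m-1/2)/4$. Fix $\eta$ such that $A\le\varepsilon$ for all small $\nu$. Let $Y\ge M+1$ be large, and $\theta(s)=\zeta_0(s/Y)$. For small $\nu$, the function $\zeta\,\theta(\psi)$ equals $1$ on the support of $\mu$. Using it as a test function in \eqref{vort}, we get
\[
m=-\int\zeta'\,\theta(\psi)\,\omega u_1+A+\nu\int\nabla\omega\cdot\nabla\bigl(\zeta\,\theta(\psi)\bigr).
\]
By \eqref{global} and \eqref{kin}, the last term is $O(Y^{-1/2})+o(1)$, where $o(1)$ refers to $\nu\to0$ at fixed $Y$. The difference $\theta(\psi)-\theta(y)$ is $O(1/Y)$ and is supported in $Y\le y\le3Y$. By the same estimates, replacing $\theta(\psi)$ with $\theta(y)$ in the first term costs $O(\eta^{-1/2}/Y)$.

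Write $-\zeta'=\chi_+-\chi_-$, where $\chi_\pm\ge0$ is supported in $\pm[d,2d]$ and has integral one. We use the identity
\[
\omega u_1=\tfrac12\partial_y(u_1^2-u_2^2)-\partial_x(u_1u_2).
\]
Together with \eqref{kin} and \eqref{thin}, it gives
\[
\int\chi_\pm\,\theta(y)\,\omega u_1=\frac12-\frac12\int_\R\chi_\pm\,u_1(x,0)^2\,dx+O(1/Y)+o(1).
\]
For $Y$ large and then $\nu$ small, we conclude that
\[
\frac12\int_\R\chi_-\,u_1(x,0)^2\,dx\ge\frac12\int_\R\chi_+\,u_1(x,0)^2\,dx+m-2\varepsilon>\frac12 .
\]
Since $\phi\ge0$, we have $u_1(x,0)\le1$. This proves (i).

By \eqref{global}, there is $X\in(-d/2,-d/4)$ with $\int_0^\infty(\omega^2+\omega_y^2)(X,y)\,dy\le C/\eta$. Hence $\omega(X,\cdot)\le\Lambda:=(C/\eta)^{1/2}$. For small $\nu$ we have $\mu=0$ in $\{x\le X\}$, and the maximum principle gives (ii).

\subsection{Proof of Theorem \ref{drag}}

The set $\{u_1\le1/2\}$ is compact. Let $(x_\nu,y_\nu)$ be one of its leftmost points. By Proposition \ref{reverse}, $x_\nu\le-d$, and we translate $x_\nu$ to $0$. In the region $x\le d/2$, which exhausts $\Omega_+$, we then have $\mu=0$ and $0\le\omega\le\Lambda$. Lemma \ref{high} gives
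\begin{equation}\label{top}
u_1\ge3/4\qquad\text{for }y\ge Y_0,\quad x\le d/2-Y_0 ,
\end{equation}
so that $y_\nu\le Y_0$.

Along a subsequence, $\psi\to\bar\psi$ in $\mathcal C^1_{loc}(\overline{\Omega_+})$ and $\omega\rightharpoonup\bar\omega$ weakly$^*$ on compact sets. The limit satisfies
\[
|y-\bar\psi|\le M,\qquad 0\le\bar\omega\le\Lambda,\qquad \nabla\cdot(\bar\omega\bar\uu)=0 .
\]
Moreover $\bar u_1\ge1/2$ for $x<0$, and $\bar u_1\le1/2$ at some point. In particular $\bar\omega\not\equiv0$.

We claim that
\begin{equation}\label{block}
\bar u_1(X,y)>0\ \text{ for all }y\ge0\qquad\Longrightarrow\qquad\bar\omega=0\ \text{ for }x<X .
\end{equation}
This is an enstrophy flux estimate, of the kind used in \cite[Lemma 2.3]{Zhang}. By \eqref{top} and local uniform convergence, there is $\sigma>0$ such that $u_1\ge\sigma$ for $X\le x\le X+\sigma$ and all small $\nu$. Let $\rho(x)=\min\{\sigma,(X+\sigma-x)_+\}^4$. In the sense of measures,
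\[
u_1\rho'+\nu\rho''\le\max_{\xi\ge0}\,(12\nu\xi^2-4\sigma\xi^3)=16\nu^3/\sigma^2 .
\]
Testing \eqref{vort} with $\rho\,\omega$ and using \eqref{global}, we obtain
\[
\nu\int\rho\,|\nabla\omega|^2=\frac12\int\omega^2(u_1\rho'+\nu\rho'')\le C\nu^2/\sigma^2 .
\]
So $\nabla\omega\to0$ in $L^2(\{x<X\})$. As $\omega$ vanishes on the wall, \eqref{block} follows.

Applied with $X<0$, \eqref{block} shows that $\bar\omega=0$ for $x<0$. Thus $\bar\psi$ satisfies the assumptions of Theorem \ref{euler}, and $\bar u_1(X_j,\cdot)>0$ for a sequence $X_j\to+\infty$. A second application of \eqref{block} gives $\bar\omega\equiv0$. This contradiction proves Theorem \ref{drag}.

\section{Existence of solutions for propulsive forces}\label{sec_thrust}

We now prove Theorem \ref{thrust} by invading $\Omega_+$ with channels. After scaling, we may take $\nu=1$. We assume $\mu\not\equiv0$, since otherwise $\uu=\ee$ is a solution. Let $\operatorname{supp}\ff\subset B_{r_0}$ with $r_0\ge1$. Flows are extended to $y<0$ by symmetry, and $[\uu]_r$ is the mean of $\uu$ over $\partial B_r$.

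We use two known facts about plane solutions with finite Dirichlet integral and no force.
\begin{enumerate}
\item[(a)] In an annulus $r_1<|\xx|<r_2$ with Dirichlet integral $D$,
\[
\bigl|[\uu]_{r_1}-[\uu]_{r_2}\bigr|\le C\Bigl(1+\frac1{r_1\max_i|[\uu]_{r_i}|}\Bigr)\sqrt D ,
\]
where $C$ is universal. This is the first basic estimate of \cite{GKR}.
\item[(b)] In an exterior domain, $\uu$ and $p$ have uniform limits at infinity, and $\omega=o(|\xx|^{-3/4})$ \cite{GW,KPR}. If the limit of $\uu$ is $U\ee$ with $U>0$, then also $|\omega|\le Ce^{-c(|\xx|-x)}$ for some $c>0$ \cite{Sazonov,Clark}.
\end{enumerate}

\subsection{Solutions in channels}

Let $\Sigma_n=\R\times(0,n)$. Poincar\'e's inequality holds in $\Sigma_n$ for divergence-free fields that are tangent to the walls and have zero flux. The Galerkin method therefore gives a solution $\uu_n$ of \eqref{NS} with
\[
\uu_n-\ee\in H^1(\Sigma_n),\qquad \psi_n=y,\quad\omega_n=0\ \text{ on }\partial\Sigma_n .
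\]
By reflection it is smooth, and $\omega_n\to0$ as $|x|\to\infty$. The maximum principle gives
\begin{equation}\label{sign}
\omega_n<0,\qquad\psi_n\ge y\qquad\text{in }\Sigma_n .
\end{equation}

Its Dirichlet integral is $D_n=\int\ff\cdot(\uu_n-\ee)$. The Poincar\'e and trace inequalities give $|[\uu_n]_n-\ee|\le C\sqrt{D_n}$. By (a), $|[\uu_n]_{r_0}|\le C(1+\sqrt{D_n})$. Hence $D_n\le C(1+\sqrt{D_n})$, and $D_n$ is bounded.

A subsequence converges locally smoothly to a solution $\uu$ of \eqref{NS} with finite Dirichlet integral. By (b) and \eqref{sign}, $\uu\to U\ee$ at infinity with $U\ge1$. It remains to show that $U\le1$.

\begin{lemma}\label{forward}
There is $r_1$ such that $u_{n,1}\ge1/2$ in $\Sigma_n\setminus B_{r_1}$ for all large $n$.
\end{lemma}

\begin{proof}
We use the function $\gamma=p+\frac12|\uu|^2-\omega\psi$ of C.J.~Amick \cite{Amick}. Outside $B_{r_0}$,
\begin{equation}\label{amick}
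\nabla\gamma=(\omega_y,-\omega_x)-\psi\nabla\omega ,
\end{equation}
so $\gamma$ is strictly monotone there along regular level curves of $\omega$.

Let $r>r_0$. Regular level curves of $\omega_n$ in $\Sigma_n$ are closed, so each of them meets $B_r$. By analyticity and Sard's theorem, they cover a dense subset of $\Sigma_n\setminus B_r$. Hence the oscillation of $\gamma_n$ outside $B_r$ is at most its oscillation on $\partial B_r$. Likewise, the maximum of $|\omega_n|$ outside $B_r$ is attained on $\partial B_r$. For the limit flow, (b) gives $\omega\to0$ and $\psi\omega\to0$ at infinity. Therefore
\begin{equation}\label{osc}
\lim_{r\to\infty}\ \limsup_{n\to\infty}\ \Bigl(\operatorname*{osc}_{\Sigma_n\setminus B_r}\gamma_n+\sup_{\Sigma_n\setminus B_r}|\omega_n|\Bigr)=0 .
\end{equation}

Suppose that, along a subsequence, $u_{n,1}(x_n,y_n)<1/2$ with $|(x_n,y_n)|\to\infty$. Set $\ell_n=\max(1,y_n)$ and
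\[
\Psi_n(x,y)=\ell_n^{-1}\psi_n(x_n+\ell_nx,\ell_ny),\qquad \xi_n=\Delta\Psi_n,\qquad U_n=\Psi_n(0,1)\ge1 .
\]
The second derivatives of $\Psi_n$ are bounded in $L^2$. Along a subsequence, $\Psi_n-U_ny$ converges weakly in $H^2_{loc}$, on a strip or on $\Omega_+$. We show that the limit is harmonic, and that the convergence holds in $\mathcal C^1$ near $(0,y_n/\ell_n)$.

If $\ell_n$ is bounded, both statements follow from \eqref{osc}. If $\ell_n\to\infty$, we write \eqref{amick} in the new variables as
\[
\nabla(\Psi_n\xi_n+\gamma_n)=\xi_n\nabla\Psi_n+\ell_n^{-1}(\partial_y\xi_n,-\partial_x\xi_n),
\]
and divide by $U_n$. Consider a rectangle at positive distance from $\{y=0\}$; it may touch the upper wall. On it $\Psi_n/U_n$ is bounded in $H^2$ and, by \eqref{sign}, bounded below by a positive constant. By \eqref{osc}, the oscillation of $\gamma_n$ there tends to zero.

The term $\xi_n\nabla\Psi_n/U_n$ is bounded in $L^{4/3}\subset W^{-1,4}$. Ne\v cas' inequality $\|g;L^4/\R\|\le C\|\nabla g;W^{-1,4}\|$ then gives
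\[
\|\xi_n;L^4\|\le C+C\ell_n^{-1}\|\xi_n;L^4\| .
\]
So $\xi_n$ is bounded in $L^4$, which gives the convergence in $\mathcal C^1$. The limits $\Psi>0$ of $\Psi_n/U_n$ and $\xi$ of $\xi_n$ satisfy $\nabla(\Psi\xi)=\xi\nabla\Psi$. Thus $\xi$ is constant, and it vanishes because it is square integrable.

In both cases, the limit of $\Psi_n-U_ny$ is harmonic and has second derivatives in $L^2$. It vanishes on $\{y=0\}$ and at $(0,1)$, and it is constant on the upper wall if there is one. Hence it is zero. It follows that $u_{n,1}(x_n,y_n)=U_n+o(1)$, a contradiction.
\end{proof}

\subsection{The limit at infinity}

Let $w=-\omega_n>0$. Then $\psi_n-y=\int_{\Sigma_n}G_n(\cdot,\xx')\,w(\xx')\,d\xx'$, where $G_n$ is the Dirichlet Green function of $\Sigma_n$. Set
\[
g(x)=\int_x^\infty(9+t^2)^{-2/3}\,dt,\qquad\text{so that }\ |g''|\le|g'|/4 .
\]
We test the equation for $w$ with $y\,g(x)$. The term on the upper wall has a favorable sign, and we obtain
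\[
\int_{\Sigma_n}y\,w\,\bigl(|g'|\,u_{n,1}-g''\bigr)\le C+\int_{\Sigma_n}g\,w\,u_{n,2}.
\]
By symmetrization, the last integral equals
\[
-\frac12\int_{\Sigma_n}\int_{\Sigma_n}\bigl(g(x)-g(x')\bigr)\,\partial_xG_n(\xx,\xx')\,w(\xx)\,w(\xx')\,d\xx\,d\xx' .
\]
It is nonpositive, because $g$ is decreasing and $G_n$ decreases with $|x-x'|$. Lemma \ref{forward} and the local bounds in $B_{r_1}$ now give $\int_{\Sigma_n}y\,w\,|g'|\le C$, uniformly in $n$.

Finally, $G_n$ is bounded by the Green function of $\Omega_+$. Taking its first angular mode, we find for $3\le R<n$ that
\[
\frac1R\int_0^\pi(\psi_n-y)(R\cos\vartheta,R\sin\vartheta)\,\sin\vartheta\,d\vartheta
\le\frac12\int_{\Sigma_n}\frac{y\,w}{\max(R,|\xx|)^2}\le CR^{-2/3}.
\]
Letting $n\to\infty$ and then $R\to\infty$, we obtain $\frac\pi2(U-1)\le0$. Hence $U=1$, and Theorem \ref{thrust} is proved.

\end{document}
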